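\documentclass{article}
\usepackage{amssymb,amsmath,amsthm}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\BigO}{\mathcal{O}}
\newcommand{\fB}{\mathfrak{B}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\eps}{\varepsilon}
\newcommand{\opnm}{\operatorname}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Singular Sets and Stationary Measures for Stochastic Fluid Models with One Damped Mode}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study stochastic differential equations with an energy-conserving quadratic drift of Euler type and a degenerate linear damping. For a generic drift in dimension at least four, any nonzero damping and noise on two modes give a unique, exponentially mixing stationary measure. Existence was previously known when more than a third of the modes are damped. If an undamped mode is forced, the tail of the measure is $\exp(-(\kappa_*+o(1))R^{3/2})$, with $\kappa_*$ explicit. A second result, without genericity, applies to Galerkin Navier-Stokes systems in which a positive proportion of the modes is undamped.
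\end{abstract}

\section{Introduction and Statement of Results}

\subsection{Partially damped systems and singular sets}

A turbulent fluid receives energy at scales where viscosity is negligible. It reaches a statistically steady state because the nonlinearity carries this energy to other scales. A finite-dimensional model for this mechanism is
\begin{equation}\label{eSDE}
dx = (B(x)-Ax)\,dt+\sigma\,dW,\qquad x\in\R^d,
\end{equation}
where $A$ is symmetric and positive semidefinite, $\sigma=\opnm{diag}(\sigma_1,\dots,\sigma_d)$, and $W$ is a standard Brownian motion. Following \cite{BBCL}, we take $B$ in the vector space $\fB$ of homogeneous quadratic vector fields with
\begin{equation}\label{eClass}
x\cdot B(x)=0,\qquad B(e_i)=0,\quad i=1,\dots,d.
\end{equation}
In suitable real coordinates, $\fB$ contains the Galerkin truncations of the Euler equations on a torus, the Sabra shell model, and the Lorenz 96 model. The generator of (\ref{eSDE}) is
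\[
\cL=(B(x)-Ax)\cdot\nabla+\frac12\sum_j\sigma_j^2\partial_j^2 .
\]
Since $\cL|x|^2\leq\sum\sigma_j^2$, solutions are global. We write $\cP_t$ for the transition kernel.

If $A$ is invertible, the energy $|x|^2$ is a Lyapunov function and a stationary probability measure exists. Otherwise energy may accumulate in $\ker A$. This situation has been studied for the Lorenz 63 system in \cite{FGH}, for random splittings in \cite{HeMa}, and for the deterministic Euler equations in \cite{EHS}. Bedrossian and Liss \cite{BL} gave sufficient conditions for (\ref{eSDE}) to have a stationary measure, and applied them to the three models above with a few undamped modes.

Bedrossian, Blumenthal, Callis, and Liss \cite{BBCL} then proved existence for generic $B\in\fB$, with noise on at least two modes, provided that
\begin{equation}\label{eTwoThirds}
\dim\ker A<2d/3 .
\end{equation}
They reached the case of a single damped mode for a modified process, in which $B$ is perturbed anew at each step of a Markov chain. Whether one damped mode suffices for (\ref{eSDE}) itself, with a fixed generic $B$, was left open. We show that it does.

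Our approach comes from the theory of non-selfadjoint operators with double characteristics. For a quadratic form $q$ with $\opnm{Re}q\geq0$, the singular space of \cite{HPS0} is the set where $\opnm{Re}q$ vanishes along the whole Hamilton flow of $\opnm{Im}q$. When this space is trivial, Viola \cite{Vi}, following \cite{HSS} and \cite{HPS}, conjugates by an exponential weight which replaces $\opnm{Re}q$ by its time average. The weight is nearly quadratic close to the doubly characteristic point and is flattened further out, so that it costs only a power of the large parameter.

Here the damping $Ax\cdot x$ plays the role of $\opnm{Re}q$, and the flow $\varphi_t$ of $B$ plays that of the Hamilton flow. We therefore define the \emph{singular set}
\begin{equation}\label{eS}
S=\{x\in\R^d\::\:A\varphi_t(x)=0\text{ for all }t\in\R\}.
\end{equation}
It is a closed cone, and it contains every coordinate axis lying in $\ker A$. These axes will play the role of the doubly characteristic points.

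\subsection{Statement of main results}

By (\ref{eClass}), no component of $B$ contains a square $x_k^2$. The coefficient of $x_i^2x_k$ in $x\cdot B(x)$ then shows that $B_i$ does not depend on $x_i$. Hence $\opnm{div}B=0$, and
\begin{equation}\label{eM}
B(se_i+y)=sM_iy+B(y),\qquad s\in\R,\quad y\in e_i^\perp,
\end{equation}
where $M_i:e_i^\perp\to e_i^\perp$ is a matrix with zero diagonal. Let $\lambda_i$ be the sum of the positive real parts of its eigenvalues, counted with multiplicity. As $\opnm{tr}M_i=0$, the matrix $-M_i$ gives the same number. We set
\begin{equation}\label{eKappa}
\kappa_*=\min\left\{\frac{2\sqrt{2\lambda_i}}{3|\sigma_i|}\::\:Ae_i=0,\ \sigma_i\neq0\right\},
\end{equation}
with $\kappa_*=+\infty$ if there is no such $i$.

\begin{theorem}\label{tMain}
Let $d\geq4$ and $A\neq0$. There is a nonzero polynomial $\Delta$ on $\fB$, depending only on $\ker A$, with the following property. If $\Delta(B)\neq0$ and at least two of the $\sigma_j$ are nonzero, then (\ref{eSDE}) has a unique stationary probability measure $\mu$. For every $\kappa>0$ there are $C,c>0$ such that
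\begin{equation}\label{eMixing}
\|\cP_t(x,\cdot)-\mu\|_{\mathrm{TV}}\leq Ce^{\kappa|x|^{3/2}}e^{-ct},\qquad x\in\R^d,\quad t\geq0 .
\end{equation}
Furthermore, $\kappa_*>0$ and
\begin{equation}\label{eTail}
\lim_{R\to\infty}R^{-3/2}\log\mu(\{|x|>R\})=-\kappa_* .
\end{equation}
\end{theorem}

\begin{remark}
The set $\{\Delta\neq0\}$ is open, dense, and of full measure. The restriction (\ref{eTwoThirds}) is removed entirely, and $\ker A$ need not be spanned by coordinate vectors. As far as we know, neither (\ref{eMixing}) nor (\ref{eTail}) was known even under (\ref{eTwoThirds}). We will see in section \ref{ssExamples} that the hypotheses on $d$, $A$, and $\sigma$ cannot be weakened.
\end{remark}

\begin{remark}
When $A$ is invertible, $\mu$ has Gaussian moments. The exponent $3/2$ has the following interpretation. Along an undamped axis, the amplitude $\rho$ moves like a Brownian motion, and the solution escapes from the axis at the rate $\lambda_i\rho$; compare \cite{Ki}. This leads to the Airy equation $\frac12\sigma_i^2u''=\lambda_i\rho u$, and hence to (\ref{eKappa}).
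\end{remark}

Particular models need not be generic. Their singular sets may contain continuous families of orbits, with many neutral directions. Our second result allows an arbitrary singular set and requires no rate of instability.

\begin{theorem}\label{tCriterion}
Let $B\in\fB$, and let every $\sigma_j$ be nonzero. Assume that
\begin{equation}\label{eGrowth}
\lim_{t\to+\infty}\|A\,D\varphi_t(x)\|=\infty\qquad\text{for every }x\in S\text{ with }|x|=1 .
\end{equation}
Then (\ref{eSDE}) has a stationary probability measure.
\end{theorem}

\begin{remark}
The case $S=\{0\}$, and certain cases in which $S$ consists of unstable equilibria, are treated in \cite{BL} through time-averaged coercivity estimates. We do not settle the problem for the unperturbed Lorenz 96 model with one damped mode, or for Navier-Stokes with a whole inertial range undamped. Theorem \ref{tMain} does apply to arbitrarily small perturbations of these models.
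\end{remark}

The paper is arranged as follows. In section \ref{sGeneric} we show that, generically, $S$ contains only coordinate axes. This is the step which removes (\ref{eTwoThirds}). In section \ref{sWeights} we construct an averaged weight and a family of quadratic weights. In section \ref{sLocal} we combine them near an undamped axis to obtain a supersolution and a subsolution. The two theorems are proved in sections \ref{sProof} and \ref{sCriterion}.

\subsection{Examples}\label{ssExamples}

We begin with the rigid body. Let $d=3$, $A=\opnm{diag}(0,0,1)$, and
\[
B(x)=(b_1x_2x_3,\ b_2x_3x_1,\ b_3x_1x_2),\qquad b_1+b_2+b_3=0 .
\]
On the open set $b_1b_2<0$, the drift annihilates $u=(1+|b_2|x_1^2+|b_1|x_2^2)^{1/2}$. The gradient of $u$ is bounded and, if two modes are forced, $\cL u$ is bounded and positive. For a stationary solution, $u(x(1))-u(x(0))$ would therefore be integrable with positive mean. This is impossible, since the two terms have the same law. Thus theorem \ref{tMain} fails for $d=3$.

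The same argument with $u=(1+|x|^2)^{1/2}$ excludes $A=0$. If only one mode is forced and this mode is undamped, then its axis is invariant and carries a Brownian motion, so (\ref{eMixing}) fails.

Our second example is the two-dimensional Galerkin Navier-Stokes system. Let $\Lambda\subset\R^2$ be a lattice and $\Lambda_N=\{k\in\Lambda:0<|k|\leq N\}$. The unknowns are the Fourier coefficients $\omega_k=\overline{\omega_{-k}}$ of the vorticity, for $k\in\Lambda_N$, and
\begin{equation}\label{eNS}
B(\omega)_m=\frac12\sum_{p+q=m}(p\times q)\left(|q|^{-2}-|p|^{-2}\right)\omega_p\omega_q .
\end{equation}
In the coordinates $\opnm{Re}\omega_k$, $\opnm{Im}\omega_k$ we have $B\in\fB$. Given $\nu>0$ and a set $\cK=-\cK$, let $(A\omega)_k=0$ for $k\in\cK$, and $(A\omega)_k=\nu|k|^2\omega_k$ otherwise.

\begin{corollary}\label{cNS}
There is $k_0=k_0(\Lambda)$ such that the following holds. Let $\cK\subset\{k_0\leq|k|\leq N/2\}$, and assume that two elements of $\cK$ which are parallel or of equal length agree up to sign. If all modes are forced, then (\ref{eSDE}) has a stationary probability measure.
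\end{corollary}

For almost every lattice, vectors of equal length agree up to sign. One may then take for $\cK$ all primitive vectors with $k_0\leq|k|\leq N/2$. As $N\to\infty$, these form a proportion $3/(2\pi^2)$ of all the modes.

\begin{proof}
We identify $S$ by a convex hull argument as in \cite{EHS}. Consider an orbit in $S$, and let $\cK'\subset\cK$ be the set of $k$ with $\omega_k\not\equiv0$. Suppose that $\cK'$ contains more than one pair $\pm k$. Its convex hull is then a polygon with $0$ in its interior. Let $p$ be an endpoint of an edge, and let $q$ be the nearest other point of $\cK'$ on this edge. Then $p+q\in\Lambda_N\setminus\cK'$, and $p+q$ is not the sum of any other pair in $\cK'$. The coefficient in (\ref{eNS}) is nonzero, so $\omega_p\omega_q\equiv0$. This contradicts analyticity in time. Hence each nonzero point of $S$ is an equilibrium supported on one pair $\pm k\in\cK$.

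To verify (\ref{eGrowth}), it suffices to find an eigenvector of the complexified linearization which has a positive eigenvalue and is not supported in $\cK$. We use the continued fractions of \cite{MS}. After a translation, $\omega_k=\omega_{-k}>0$. Let $k^\perp$ be the rotation of $k$ by a right angle for which $k^\perp\times k>0$. If $k_0$ is large, there is $\ell\in\Lambda$ with $|\ell-k^\perp/2|\leq|k|/10$. The numbers
\[
\beta_n=1-|k|^2/|\ell+nk|^2
\]
then satisfy $\beta_0<-1$ and $0<\beta_n<1$ for $n\neq0$. The $n$ with $\ell+nk\in\Lambda_N$ form an interval $I$ containing $-1,0,1$. These modes span an invariant subspace, on which the linearization is a positive multiple of $(w_n)\mapsto(\beta_{n-1}w_{n-1}-\beta_{n+1}w_{n+1})$. With $\psi_n=\beta_nw_n$, extended by zero outside $I$, we must find $s>0$ such that
\begin{equation}\label{eChain}
s\psi_n/\beta_n=\psi_{n-1}-\psi_{n+1},\qquad n\in I .
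\end{equation}
Put $t_n=0$ outside $I$, and $t_{\pm n}=(s/\beta_{\pm n}+t_{\pm(n+1)})^{-1}$ for $n\geq1$ with $\pm n\in I$. Set $\psi_0=1$ and $\psi_{\pm n}=\pm t_{\pm n}\psi_{\pm(n-1)}$. Then (\ref{eChain}) holds for $n\neq0$, and for $n=0$ it reads
\[
t_1+t_{-1}=s/|\beta_0| .
\]
Since $0\leq t_n\leq1/s$, we have $s/(1+s^2/\beta_{\pm1})\leq t_{\pm1}\leq1/s$. The left side is thus the larger one for small $s$ and the smaller one for large $s$, so a root exists. No $\psi_n$ with $n\in I$ vanishes, and $|\ell+nk|>N-|k|\geq N/2$ at the endpoints of $I$. The eigenvector is therefore not supported in $\cK$, and theorem \ref{tCriterion} applies.
\end{proof}

\section{The singular set of a generic nonlinearity}\label{sGeneric}

We must count the conditions imposed on $B$ by requiring that the orbit of a given point stay in a hyperplane. These conditions are homogeneous in $B$. Over $\C$, it therefore suffices to count them on a linear subspace of $\fB$, and we choose a subspace on which the flow is linear.

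\subsection{The linear case}

On $\C^n$ we use the bilinear form $u\cdot v=\sum u_jv_j$, and $\perp$ refers to this form.

\begin{lemma}\label{lLinear}
Let $u,v\in\R^n$ be linearly independent. Then
\[
V=\{Z\in\mathfrak{so}(n,\C)\::\:u\cdot Z^mv=0\text{ for all }m\geq1\}
\]
has codimension at least $n-1$ in the space $\mathfrak{so}(n,\C)$ of antisymmetric matrices.
\end{lemma}

\begin{proof}
Let $Y,Y'\subset\C^n$ be subspaces and $r=\dim(Y\cap Y')$. The kernel of $Y\otimes Y'\to\bigwedge^2\C^n$ is $\opnm{Sym}^2(Y\cap Y')$. The requirement that $y'\cdot Zy=0$ on $Y\times Y'$ therefore imposes
\begin{equation}\label{eCount}
\dim Y\,\dim Y'-r(r+1)/2
\end{equation}
independent linear conditions on $Z$.

Let $v_0$ be the orthogonal projection of $v$ to $u^\perp$. It is real and nonzero. To $Z\in V$ we associate the subspace
\[
E=\opnm{span}\{Z^mv:m\geq1\}\subset u^\perp,\qquad p=\dim E .
\]
We sort the possible $E$ into finitely many constructible families. For each family, we show that the number of conditions which $E$ imposes on $Z$ exceeds the dimension of the family by at least $n-1$.

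Suppose first that $v_0\in E$. Then $E=\C v_0\oplus E'$, where $E'$ is a $(p-1)$-plane in the nondegenerate $(n-2)$-dimensional space $\{u,v_0\}^\perp$. The number $r=\dim(E\cap E^\perp)$ is the corank of a Gram matrix of $E'$. The map from linearly independent tuples to their Gram matrices is a submersion, and symmetric matrices of corank $r$ have codimension $r(r+1)/2$. For fixed $p$ and $r$, these $E$ thus form a family of dimension at most
\[
(p-1)(n-1-p)-r(r+1)/2 .
\]
Since $ZE\subset E$, we may apply (\ref{eCount}) to $E$ and $E^\perp$. This gives $p(n-p)-r(r+1)/2$ conditions, and the difference is $n-1$.

Suppose next that $v_0\notin E$. Then $v\notin E$, and $Y=E+\C v$ has dimension $p+1$. For a basis $w_1,\dots,w_p$ of $E$, form the $p\times(p+1)$ matrix $(H\,|\,g)$ with $H_{ij}=w_i\cdot w_j$ and $g_i=w_i\cdot v=w_i\cdot v_0$. Its kernel has dimension $r=\dim(Y\cap E^\perp)$, so its left kernel has dimension $s=r-1$. Choosing the left kernel first, we see that such matrices, with $H$ symmetric, form a set of dimension at most
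\[
s(p-s)+\tfrac12(p-s)(p-s+1)+(p-s).
\]
Their codimension among all pairs $(H,g)$ is thus at least $s(s+1)/2+s=r(r+1)/2-1$. The map $(w_i)\mapsto(H,g)$ is a submersion, because $w_1,\dots,w_p,v_0$ are independent in the nondegenerate space $u^\perp$. For fixed $p$ and $r$, these $E$ therefore form a family of dimension at most
\[
p(n-1-p)-r(r+1)/2+1 .
\]
Since $ZY\subset E$, we may apply (\ref{eCount}) to $Y$ and $E^\perp$. This gives $(p+1)(n-p)-r(r+1)/2$ conditions, and the difference is again $n-1$.
\end{proof}

\subsection{The general case}

\begin{proposition}\label{pGeneric}
Let $d\geq4$ and $A\neq0$. There is a nonzero polynomial $\Delta$ on $\fB$, depending only on $\ker A$, such that $\Delta(B)\neq0$ implies the following:
\begin{itemize}
\item[(i)] $S$ consists of the origin and the coordinate axes contained in $\ker A$;
\item[(ii)] no $M_i$ has an eigenvalue on the imaginary axis;
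\item[(iii)] $e_j$ is a cyclic vector for $M_i$ whenever $j\neq i$.
\end{itemize}
\end{proposition}

Generic instability of the axes and generic hypoellipticity already appear in \cite{BBCL}. The new assertion is (i).

\begin{proof}
We use the elementary dimension theory of semialgebraic sets \cite{BCR}. In particular, a semialgebraic subset of $\fB$ of positive codimension lies in the zero set of a nonzero polynomial.

Fix a unit vector $\xi\perp\ker A$, and let $X$ be the unit sphere of $\xi^\perp\subset\R^d$, so that $\dim X=d-2$. Let $X'$ be the set of $x\in X$ for which some $k$ satisfies $x_k\neq0$ and $e_k\notin\opnm{span}(x,\xi)$. A point of $X\setminus X'$ lies on a coordinate axis, or in a coordinate plane containing $\xi$. Hence $X\setminus X'$ is finite.

By analyticity, the orbit of $x\in X$ stays in $X$ exactly when $B$ belongs to
\[
V_x=\{B\in\fB\otimes\C\::\:(B(y)\cdot\nabla_y)^m(\xi\cdot y)|_{y=x}=0\text{ for all }m\geq1\}.
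\]
These equations are homogeneous in $B$, so every irreducible component of $V_x$ contains the origin. Let $x\in X'$, take $k$ as above, and let $u,v$ be the projections of $\xi,x$ to $e_k^\perp$. They are linearly independent. Consider the linear subspace
\[
F_k=\{B(y)=y_kZy\::\:Z^t=-Z,\ Ze_k=0\}\subset\fB\otimes\C .
\]
On $F_k$, the equations of $V_x$ become $x_k^m\,u\cdot Z^mv=0$. By lemma \ref{lLinear} with $n=d-1$, the set $V_x\cap F_k$ has codimension at least $d-2$ in $F_k$. Each component $V'$ of $V_x$ meets $F_k$, so the affine dimension theorem \cite[Proposition I.7.1]{Hart} gives
\[
\dim V'+\dim F_k-\dim\fB\leq\dim(V'\cap F_k)\leq\dim F_k-(d-2).
\]
Thus $V_x$, and with it the real set $V_x\cap\fB$, has codimension at least $d-2$.

It follows that the semialgebraic set $\{(B,x)\in\fB\times X':B\in V_x\}$ has dimension at most $\dim\fB$. For $B$ outside a set of positive codimension, its fiber over $B$ is finite. For such $B$, only finitely many points have their orbit in $X$. As orbits are connected, these points are equilibria.

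We next exclude equilibria in $X$ which are not on an axis. If $x$ is not on an axis and $x_k\neq0$, the real elements of $F_k$ show that the range of the linear map $B\mapsto B(x)$ contains $\{x,e_k\}^\perp$. The points of $X$ with exactly two nonzero coordinates form a set of dimension at most $1$, and at each of them the map has rank at least $d-2\geq2$. If $x$ has three or more nonzero coordinates, the spaces $\{x,e_k\}^\perp$ are distinct, and the rank is $d-1>\dim X$. In both cases, the $B$ having such an equilibrium form a set of positive codimension. Since $\ker A\subset\xi^\perp$, this proves (i).

Finally, any matrix $M$ with zero diagonal occurs as $M_i$: take $B(se_i+y)=sMy-(My\cdot y)e_i$. Condition (iii) is the nonvanishing of a determinant, and it holds for a cyclic permutation matrix. Condition (ii) holds when the resultant of $\det(z-M_i)$ and $\det(z+M_i)$ is nonzero. This is the case for the companion matrix of $(z-1)^{d-2}(z+d-2)$, whose diagonal is zero. We take for $\Delta$ the product of the finitely many polynomials obtained.
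\end{proof}

Until the end of section \ref{sProof}, we assume (i)--(iii) and that two of the $\sigma_j$ are nonzero.

\section{Exponential weights}\label{sWeights}

Conjugating $\cL$ by $e^\Phi$ produces the zeroth order term
\[
\cH(\Phi):=e^{-\Phi}\cL e^{\Phi}=\cL\Phi+\frac12|\sigma\nabla\Phi|^2 .
\]
We want to make this term negative near infinity. We write $r=|x|$ and $\theta=x/r$.

\subsection{The averaged weight}

On the unit sphere, which $\varphi_t$ preserves, let $a(\theta)=A\theta\cdot\theta$. As in section 2.1 of \cite{Vi}, we put
\[
\langle a\rangle(\theta)=\int_0^1a(\varphi_t\theta)\,dt,\qquad G(\theta)=-\int_0^1(1-t)\,a(\varphi_t\theta)\,dt .
\]
The average $\langle a\rangle$ is nonnegative and, by analyticity in $t$, vanishes only on $S$. We extend these functions to be homogeneous of degree zero. An integration by parts in $t$ gives
\[
B\cdot\nabla G=r\,(a-\langle a\rangle).
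\]
For $\kappa>0$, define
\[
\Psi=\kappa r^{3/2}+\frac{3\kappa}{2}r^{1/2}G .
\]
We have $B\cdot\nabla r=0$ and $Ax\cdot\nabla r=ra$. Therefore, for $r\geq1$,
\begin{align}
\nabla\Psi&=\frac{3\kappa}{2}r^{1/2}\theta+\BigO(r^{-1/2}),\label{eGradPsi}\\
\cH(\Psi)&=-\frac{3\kappa}{2}r^{3/2}\langle a\rangle+\frac{9\kappa^2}{8}\,r\,|\sigma\theta|^2+\BigO(r^{1/2}).\label{eExterior}
\end{align}
The first term of (\ref{eExterior}) dominates outside any conic neighborhood of $S$. Near $S$, a further weight is needed to compensate for the second term.

\subsection{The quadratic weight}\label{ssQuadratic}

Fix $e=\pm e_i$ with $Ae=0$. On $e^\perp$, let $M=\pm M_i$ with the same sign, and let $\Gamma=\opnm{diag}(\sigma_j^2)_{j\neq i}$. The following is a standard property of algebraic Riccati equations, and we include its proof.

\begin{lemma}\label{lRiccati}
For real $\eta$ near $0$, there is a quadratic form $Q_\eta(y)=\frac12P_\eta y\cdot y$ on $e^\perp$ such that
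\begin{equation}\label{eRiccati}
My\cdot\nabla Q_\eta-\frac12|\sigma\nabla Q_\eta|^2=\eta|y|^2 .
\end{equation}
The number $\lambda(\eta)=\frac12\opnm{tr}(\Gamma P_\eta)$ tends to $\lambda_i$ as $\eta\to0$, and $Q_\eta$ is positive definite for $\eta<0$.
\end{lemma}

\begin{proof}
We must solve $M^tP+PM-P\Gamma P=2\eta I$ with $P$ symmetric. By (ii), $e^\perp$ is the sum of the stable and unstable subspaces of $M$. Let $\Pi$ be the projection onto the unstable subspace along the stable one, written in a basis of its range, so that $\Pi M=M_u\Pi$. Put
\[
J=\int_0^\infty e^{-tM_u}\,\Pi\Gamma\Pi^t\,e^{-tM_u^t}\,dt,\qquad\text{so that}\qquad M_uJ+JM_u^t=\Pi\Gamma\Pi^t .
\]
Some $j\neq i$ has $\sigma_j\neq0$, and $\Pi e_j$ is cyclic for $M_u$ by (iii). Hence $J$ is positive definite. The matrix $P_0=\Pi^tJ^{-1}\Pi$ solves the equation with $\eta=0$, and $\opnm{tr}(\Gamma P_0)=2\opnm{tr}M_u=2\lambda_i$.

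The matrix $\tilde M=M-\Gamma P_0$ agrees with $M$ on $\ker\Pi$, and $\Pi\tilde M=-JM_u^tJ^{-1}\Pi$. Its spectrum therefore lies in $\{\opnm{Re}z<0\}$. The linearization $Y\mapsto\tilde M^tY+Y\tilde M$ of the equation at $P_0$ is thus invertible, and the implicit function theorem gives $P_\eta$. For small $\eta<0$, the matrix $\tilde M_\eta=M-\Gamma P_\eta$ still has its spectrum in $\{\opnm{Re}z<0\}$, and
\[
\tilde M_\eta^tP_\eta+P_\eta\tilde M_\eta=2\eta I-P_\eta\Gamma P_\eta<0 .
\]
Integrating along $e^{t\tilde M_\eta}$ shows that $P_\eta>0$.
\end{proof}

\section{Local estimates near an undamped axis}\label{sLocal}

We keep the notation of section \ref{ssQuadratic}. Writing $x=\rho e+y$ with $y\perp e$, we put
\[
\cC_\delta=\{|y|\leq\delta\rho\},\qquad q(x)=\rho\,Q_\eta(y),\qquad\zeta=\rho|y|^2 ,
\]
where $0<\delta<1$. Thus $q$ is the quadratic weight in the rescaled variable $\rho^{1/2}y$.

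\begin{lemma}\label{lLocal}
On $\cC_\delta\cap\{\rho\geq1/\delta\}$ we have, with constants independent of $\delta$,
\begin{equation}\label{eLocal}
\cL q-\frac12|\sigma\nabla q|^2=\rho\left(\lambda(\eta)+\eta\zeta+\BigO(\delta\zeta)\right),\qquad|\sigma\nabla q|^2=\BigO(\rho\zeta).
\end{equation}
If a vector $v$ is $\BigO(\rho^{1/2})$ and its component in $e^\perp$ is $\BigO(\delta\rho^{1/2})$, then
\begin{equation}\label{eCross}
\sigma v\cdot\sigma\nabla q=\BigO(\delta\rho(1+\zeta)).
\end{equation}
\end{lemma}

\begin{proof}
We use (\ref{eM}), the fact that $Ax=Ay\in e^\perp$, and the linearity of $q$ in $\rho$. They give
\begin{align*}
\cL q&=\rho^2My\cdot\nabla Q_\eta+\rho\lambda(\eta)+\BigO(\rho|y|^3+\rho|y|^2+|y|^4),\\
|\sigma\nabla q|^2&=\rho^2|\sigma\nabla Q_\eta|^2+\BigO(|y|^4).
\end{align*}
All the errors are $\BigO(\delta\rho^2|y|^2)=\BigO(\delta\rho\zeta)$, so (\ref{eLocal}) follows from (\ref{eRiccati}). Since $\sigma$ is diagonal, the left side of (\ref{eCross}) is $\BigO(\rho^{1/2}|y|^2+\delta\rho^{3/2}|y|)=\BigO(\delta\rho\zeta^{1/2})$.
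\end{proof}

The weight $q$ is of size $r^3$ at the edge of the cone. In the spirit of \cite{HPS} and \cite{Vi}, we flatten it before cutting it off, so that its exponential is only polynomially large.

\begin{proposition}\label{pSuper}
Assume that $9\kappa^2\sigma_i^2/8<\lambda_i$. For every sufficiently small $\delta$, there are $c>0$ and $w\in C^\infty(\R^d\setminus\{0\})$, supported in $\cC_\delta$, such that for large $r$ we have $w=\BigO(\log r)$ and
\begin{align}
\cH(\Psi-w)&\leq-cr&&\text{on }\cC_{\delta/2},\label{eSuperIn}\\
\cH(\Psi-w)&\leq\cH(\Psi)+\BigO(r\log r)&&\text{everywhere}.\label{eSuperOut}
\end{align}
\end{proposition}

\begin{proof}
Choose $\eta>0$ and $\lambda'$ with $9\kappa^2\sigma_i^2/8<\lambda'<\lambda(\eta)$. For a large constant $K$, let $f(t)=K\opnm{arsinh}(t/K)$. Then
\begin{equation}\label{ef}
(1+|t|/K)^{-1}\leq f'(t)\leq1,\qquad|f''(t)|\leq f'(t)/K .
\end{equation}
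Let $\chi$ be smooth and homogeneous of degree zero, with values in $[0,1]$, supported in $\cC_\delta$, and equal to $1$ near $\cC_{\delta/2}$. We take $w=\chi f(q)$, which is $\BigO(\log r)$.

Write $\nabla(\Psi-w)=v-\chi f'(q)\nabla q$, where $v=\nabla\Psi-f(q)\nabla\chi$. By (\ref{eGradPsi}), the estimate (\ref{eCross}) applies to $v$ with constants independent of $\delta$ and $K$, once $r$ is large depending on $\delta$ and $K$. Expanding, we find
\[
\cH(\Psi-w)=\cH(\Psi)-\chi f'(q)\,T_1+T_2,
\]
where
\begin{align*}
T_1&=\cL q-\frac12\left(\chi f'(q)-\frac{f''(q)}{f'(q)}\right)|\sigma\nabla q|^2+\sigma v\cdot\sigma\nabla q,\\
T_2&=-f(q)\cL\chi-f'(q)\,\sigma\nabla\chi\cdot\sigma\nabla q+\frac12|\sigma v|^2-\frac12|\sigma\nabla\Psi|^2 .
\end{align*}
The term $T_2$ vanishes on $\cC_{\delta/2}$. It is $\BigO(r\log r)$ everywhere, because $\cL\chi=\BigO(r)$, $\nabla\chi=\BigO(r^{-1})$, and $\nabla q=\BigO(r^2)$.

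By lemma \ref{lLocal} and (\ref{ef}), for $\delta$ small and $K$ large we have on $\cC_\delta$
\[
T_1\geq\rho\left(\lambda(\eta)-C\delta+(\eta-C\delta-C/K)\zeta\right)\geq\rho\,(\lambda'+\eta\zeta/2).
\]
Since $|q|\leq C\zeta$, increasing $K$ if necessary gives
\[
f'(q)\,T_1\geq\rho\,\frac{\lambda'+\eta\zeta/2}{1+C\zeta/K}\geq\lambda'\rho .
\]
This proves (\ref{eSuperOut}). On $\cC_{\delta/2}$ we use (\ref{eExterior}) and $\langle a\rangle\geq0$ to obtain
\[
\cH(\Psi-w)\leq r\left(9\kappa^2\sigma_i^2/8-\lambda'+\BigO(\delta)\right)+\BigO(r^{1/2}),
\]
which gives (\ref{eSuperIn}).
\end{proof}

Reversing the sign of $\eta$ shows that this threshold for $\kappa$ is exact.

\begin{proposition}\label{pSub}
Assume that $9\kappa^2\sigma_i^2/8>\lambda_i$. There are $\eta<0$ and $T>0$ such that the function $\Theta=\kappa\rho^{3/2}-q$, defined for $\rho>0$, satisfies $\cH(\Theta)>0$ on $\{\Theta\geq T\}$. On this set, $|y|=\BigO(\rho^{1/4})$.
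\end{proposition}

\begin{proof}
Choose $\eta<0$ with $\lambda(\eta)<9\kappa^2\sigma_i^2/8$. Since $Q_\eta$ is positive definite, $\Theta\geq T$ implies $\kappa\rho^{3/2}\geq T$ and $|y|^2\leq C\rho^{1/2}$. For any $\delta$, this set therefore lies in $\cC_\delta\cap\{\rho\geq1/\delta\}$ when $T$ is large. The drift of $\rho$ is $e\cdot B(y)$, so
\[
\cH(\kappa\rho^{3/2})=\frac98\kappa^2\sigma_i^2\rho+\BigO(\rho^{-1/2}+\rho^{1/2}|y|^2).
\]
Applying lemma \ref{lLocal} with $v=\nabla(\kappa\rho^{3/2})$, we obtain
\[
\cH(\Theta)\geq\rho\left(\frac98\kappa^2\sigma_i^2-\lambda(\eta)+|\eta|\zeta-C\delta(1+\zeta)\right).
\]
This is positive for small $\delta$.
\end{proof}

\section{Proof of theorem \ref{tMain}}\label{sProof}

\subsection{The global weight}

Each $\lambda_i$ is positive, by (ii) and $\opnm{tr}M_i=0$, so $\kappa_*>0$. Let $0<\kappa<\kappa_*$. Proposition \ref{pSuper} applies to every $e=\pm e_i$ in $\ker A$. With a common $\delta$, it gives functions $w_e$ with disjoint supports. Let $\Phi\in C^\infty(\R^d)$ agree with $\Psi-\sum_ew_e$ for large $r$, so that
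\begin{equation}\label{ePhi}
\Phi=\kappa r^{3/2}+\BigO(1+r^{1/2}).
\end{equation}
On the cones $\cC_{\delta/2}$ we have $\cH(\Phi)\leq-cr$ for large $r$. Outside them, $\langle a\rangle$ is bounded below by a positive constant, by (i) and compactness. There (\ref{eExterior}) and (\ref{eSuperOut}) give $\cH(\Phi)\leq-cr^{3/2}$ for large $r$. In particular,
\begin{equation}\label{eLyap}
\cL e^\Phi\leq-e^\Phi+C,\qquad\text{and hence}\qquad\cP_te^\Phi\leq e^{-t}e^\Phi+C .
\end{equation}

\subsection{Existence, uniqueness, and mixing}

Fix $j\neq k$ with $\sigma_j\sigma_k\neq0$. For a constant vector field $v\perp e_j$, (\ref{eM}) gives
\[
[e_j,[v,B-Ax]]=M_jv .
\]
Starting from $v=e_k$ and using (iii), we see that the parabolic H\"ormander condition holds everywhere. Hence $\cP_1(x,\cdot)$ has a density which is smooth in both variables \cite{Ho}, \cite{IK}.

We next show that $\cP_1(x,U)>0$ for every $x$ and every nonempty open set $U$. Since the noise is additive, the solution depends continuously on the Brownian path. It thus suffices to steer $x$ into $U$ in time $1$ by controls in the directions $e_j$ and $e_k$. We use a scaling argument of the type found in \cite{JK}. Writing the state as $se_j+y$, we may prescribe $s(t)$ freely, and
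\[
\dot y=s(M_jy-\pi Ae_j)+\pi(B(y)-Ay)+h(t)e_k,
\]
where $\pi$ is the orthogonal projection onto $e_j^\perp$ and $h$ is a control.

Let the system run without control until time $1-\eps-2\eps^2$. Then move $s$ linearly to $1/\eps$ in time $\eps^2$, hold it there for time $\eps$, and move it to its target value in time $\eps^2$. The two short stages change $y$ by $\BigO(\eps)$. In the middle stage we use the time variable $\tau=t/\eps$ and the control $h=\eps^{-1}h_0(\tau)$. The equation becomes
\[
\frac{dy}{d\tau}=M_jy-\pi Ae_j+h_0(\tau)e_k+\BigO(\eps)
\]
on an interval of length one. By (iii), the limiting affine system satisfies Kalman's rank condition, so a suitable $h_0$ joins any two given points. Letting $\eps\to0$ proves the claim.

Choose bounded open sets $U,U'$ such that the density of $\cP_1$ is bounded below by a positive constant on $U\times U'$. The function $\cP_1(\cdot,U)$ is positive and lower semicontinuous. On each compact set of initial points we therefore have
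\begin{equation}\label{eMinor}
\cP_2(x,\cdot)\geq c\,\opnm{Leb}|_{U'}\qquad\text{for some }c>0 .
\end{equation}

We now recall Harris' theorem \cite{HaMa}. Suppose that a Markov kernel $\cP$ satisfies $\cP V\leq\gamma V+C$, with $V\geq0$ and $\gamma<1$. Suppose also that, on each sublevel set of $V$, the measures $\cP(x,\cdot)$ dominate a common nonzero measure. Then $\cP$ has a unique invariant probability measure $\mu$, the function $V$ is $\mu$-integrable, and
\[
\|\cP^n(x,\cdot)-\mu\|_{\mathrm{TV}}\leq C'(1+V(x))e^{-cn}.
\]
By (\ref{eLyap}) and (\ref{eMinor}), this applies to $\cP_2$ with $V=e^\Phi$. By uniqueness, $\mu$ is invariant under every $\cP_t$. The total variation distance to $\mu$ is nonincreasing in $t$, and $\kappa$ in (\ref{ePhi}) may be taken arbitrarily small, so (\ref{eMixing}) follows.

\subsection{The tail}

We have $\int e^\Phi\,d\mu<\infty$ for every $\kappa<\kappa_*$. By (\ref{ePhi}) and Markov's inequality, the upper limit in (\ref{eTail}) is at most $-\kappa_*$.

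For the lower limit, we may assume that $\kappa_*$ is finite. We test $\mu$ against a subsolution; compare the non-integrability criteria in \cite{Hai}. Let $\kappa>\kappa_*$, let $i$ attain the minimum in (\ref{eKappa}), and take $\Theta$ and $T$ from proposition \ref{pSub} with $e=e_i$. Choose a smooth convex function $F$ which vanishes on $(-\infty,e^T]$ and satisfies $0<F'\leq1$ on $(e^T,\infty)$. The function $u=F(e^\Theta)$, extended by zero, is smooth on $\R^d$, and
\[
\cL u\geq F'(e^\Theta)e^\Theta\cH(\Theta)\geq0 .
\]
The last inequality is strict on the nonempty open set $\{\Theta>T\}$. This set has positive $\mu$-measure, because $\mu=\mu\cP_1$.

Let $g:\R\to[0,1]$ be smooth, equal to $1$ on $(-\infty,0]$ and to $0$ on $[1,\infty)$, and put $g_R=g(\rho-R)$. Since $|y|=\BigO(\rho^{1/4})$ on the support of $u$, the function $g_Ru$ has compact support. Thus $\int\cL(g_Ru)\,d\mu=0$, and for large $R$,
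\begin{align*}
0<c\leq\int g_R\,\cL u\,d\mu&=-\int\left(u\,\cL g_R+\sigma\nabla g_R\cdot\sigma\nabla u\right)d\mu\\
&\leq R^Ce^{\kappa(R+1)^{3/2}}\mu(\{|x|>R\}),
\end{align*}
with $c$ and $C$ independent of $R$. The lower limit in (\ref{eTail}) is therefore at least $-\kappa$. Letting $\kappa$ decrease to $\kappa_*$ finishes the proof of theorem \ref{tMain}. \qed

\section{Proof of theorem \ref{tCriterion}}\label{sCriterion}

We again integrate the damping along the flow. A bound on the Fisher information now takes the place of the quadratic model.

For $0<\eps\leq1$, replace $A$ by $A_\eps=A+\eps I$, and let $\cL_\eps$ be the corresponding generator. As $A_\eps$ is invertible and $\cL_\eps$ is elliptic, there is a stationary probability measure $\mu_\eps=f\,dx$ with a smooth positive density and moments of all orders. Below, $C$ is independent of $\eps$, $R$, and $t$, while $C_t$ may depend on $t$. From $\int\cL_\eps|x|^2\,d\mu_\eps=0$ we obtain
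\begin{equation}\label{eEnergy}
\int\left(|Ax|^2+|A_\eps x|^2\right)d\mu_\eps\leq C .
\end{equation}

We next derive the standard entropy balance; see \cite{BR} for general results of this kind. Let $\vartheta\in C_0^\infty((0,\infty);[0,1])$, and define $\beta$ by $\beta''(s)=\vartheta(s)/s$ and $\beta(0)=\beta'(0)=0$. Then $0\leq\beta(s)\leq C_\vartheta s$ and $0\leq s\beta'(s)-\beta(s)\leq s$. Since $\cL_\eps^*f=0$ and $\opnm{div}B=0$,
\[
\cL_\eps^*(\beta(f))=\frac12\beta''(f)|\sigma\nabla f|^2-(f\beta'(f)-\beta(f))\opnm{tr}A_\eps .
\]
Integrate against $\chi_n(x)=\chi_1(x/n)$, where $\chi_1$ is a radial cutoff function equal to $1$ near $0$. As $B\cdot\nabla\chi_n=0$, the functions $\cL_\eps\chi_n$ are uniformly bounded and tend to zero pointwise. Letting $n\to\infty$ and then $\vartheta\uparrow1$, we find $\int|\sigma\nabla f|^2f^{-1}\,dx\leq2\opnm{tr}A_\eps$. By the Cauchy-Schwarz inequality,
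\begin{equation}\label{eFisher}
\int|\nabla f|\,dx\leq C .
\end{equation}

Fix an index $j$. For $t\geq0$, put
\[
F_t(x)=r\,e_j\cdot A\varphi_t(\theta)=e_j\cdot A\varphi_{t/r}(x),\qquad N_t=(1+F_t^2)^{1/2}.
\]
The function $F_t$ is homogeneous of degree one, and $B\cdot\nabla F_t=r\,\partial_tF_t$. For $R\geq1$, let $\psi_R=\psi(r/R)$, where $\psi$ is smooth with values in $[0,1]$, vanishes on $[0,1]$, and equals $1$ on $[2,\infty)$. The bounded function
\[
u=\frac{\psi_R}{r}\int_0^tN_s\,ds
\]
satisfies $B\cdot\nabla u=\psi_R(N_t-N_0)$ and $|\nabla u|+|\nabla^2u|\leq C_t/R$. The identity $\int\cL_\eps u\,d\mu_\eps=0$ and (\ref{eEnergy}) therefore give
\begin{equation}\label{eTransport}
\int\psi_RN_t\,d\mu_\eps\leq C+C_t/R .
\end{equation}

Now let $Y=\nabla F_t/(1+|\nabla F_t|^2)^{1/2}$ and $m_t=Y\cdot\nabla F_t$. Both are homogeneous of degree zero, $|Y|\leq1$, and $m_t\geq\max(0,|\nabla F_t|-1)$. We integrate $\opnm{div}(\psi_R\arctan(F_t)Y)$ against $f$. An integration by parts and (\ref{eFisher}) give
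\[
\int\psi_R\,m_tN_t^{-2}\,d\mu_\eps\leq C+C_t/R .
\]
Combining this with (\ref{eTransport}) by H\"older's inequality, we obtain
\begin{equation}\label{eGradBound}
\int\psi_R\,m_t^{1/3}\,d\mu_\eps\leq C+C_t/R .
\end{equation}

Compactify $\R^d$ by a sphere at infinity. Along a sequence $\eps\to0$, the measures $\mu_\eps$ converge weakly to $\mu+\mu_\infty$, where $\mu$ is carried by $\R^d$ and $\mu_\infty$ by the sphere. We let $\eps\to0$ and then $R\to\infty$. Since $N_t\geq R\,|e_j\cdot A\varphi_t(\theta)|$ on the support of $\psi_R$, the bound (\ref{eTransport}) shows that $A\varphi_t=0$ on the support of $\mu_\infty$ for all $t\geq0$. By analyticity, this support lies in $S$.

At a unit vector $x\in S$ we have $\partial_tA\varphi_t(x)=0$, so $\nabla F_t(x)$ is the $j$-th row of $A\,D\varphi_t(x)$. Summing (\ref{eGradBound}) over $j$ therefore gives
\[
\int\|A\,D\varphi_t\|^{1/3}\,d\mu_\infty\leq C,\qquad t\geq0 .
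\]
By (\ref{eGrowth}) and Fatou's lemma, $\mu_\infty=0$. Hence $\mu_\eps$ converges weakly on $\R^d$ to the probability measure $\mu$. For a bounded Lipschitz function $g$, the semigroups with damping $A_\eps$ satisfy $\cP_t^\eps g\to\cP_tg$ locally uniformly, by continuous dependence on $\eps$ and the uniform bound $\cL_\eps|x|^2\leq C$. Passing to the limit in $\int\cP_t^\eps g\,d\mu_\eps=\int g\,d\mu_\eps$ shows that $\mu$ is stationary. This proves theorem \ref{tCriterion}. \qed

\end{document}
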